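\documentclass[12pt,a4paper]{amsart}
\usepackage[textwidth=15cm,textheight=22cm,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{problem}{Problem}
\newtheorem{openproblem}{Open problem}[section]
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\title[A prime geodesic theorem for limit cycles]{A prime geodesic theorem for the limit cycles of a generic holomorphic foliation of the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
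\subjclass[2020]{Primary 37F75; Secondary 32U40, 34M45, 37C35, 37D40.}
\keywords{Holomorphic foliation, complex limit cycle, harmonic current, Poincar\'e metric, geodesic flow.}
\begin{document}
\begin{abstract}
We count the complex limit cycles of a holomorphic foliation of $\PP^2$ with hyperbolic singularities and no invariant algebraic curve. Consider the cycles that contract at a definite rate and satisfy a moment bound near the singular set. The number of those with Poincar\'e length at most $R$ is asymptotic to $e^R/R$, whatever the foliation and its degree $d$.

Almost all of these cycles equidistribute towards the harmonic measure of Forn\ae ss and Sibony, and their multipliers decay at the rate $(d+2)/(d-1)$.

The main step is to show that the leafwise geodesic flow is mixing. No error term is obtained.
\end{abstract}
\maketitle

\section{Introduction}

All leaves of a generic foliation of $\PP^2$ have the same asymptotic distribution, described by one harmonic current. The problems of Dinh and Sibony \cite{DS} studied by Chen \cite{Chen} concern the way large discs in a leaf approach such a current. For a holomorphic map, equidistribution of orbits has a companion theorem about periodic orbits. For a foliation, the periodic objects are the complex limit cycles. We count them and determine their distribution.

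\subsection{The counting problem}

Throughout, $\F$ is a holomorphic foliation of degree $d\ge2$ on $\PP^2$, with singular set $E$, and $M=\PP^2\setminus E$. We assume that all singularities are hyperbolic (the ratio of the eigenvalues is not real) and that there is no invariant algebraic curve. These conditions hold for almost every foliation of degree $d$ \cite{LNS}.

The leaves carry their Poincar\'e metric, of curvature $-1$ and area form $\omega_{\mathrm P}$. By \cite{FS10} there is a unique positive $dd^c$-closed current $T$ directed by $\F$ such that $\mu=T\wedge\omega_{\mathrm P}$ is a probability measure.

A hyperbolic limit cycle is a free homotopy class of loops in a leaf whose holonomy has a multiplier of modulus different from $1$. Except for loops around punctures, such a class contains a unique closed geodesic. From now on, a \emph{limit cycle} is a primitive closed geodesic $\gamma$ of this kind, oriented so that its multiplier satisfies $|\rho(\gamma)|<1$. Its length is $\ell(\gamma)$.

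Petrovskii and Landis \cite{PL} introduced complex limit cycles in their attempt on Hilbert's sixteenth problem, hoping to bound their number. Ilyashenko \cite{Il} proved that a generic polynomial vector field has infinitely many. The following question remains.

\begin{problem}
How many limit cycles of length at most $R$ does $\F$ have, and how are they distributed?
\end{problem}

\subsection{The three results}

Fix $p>1$ close enough to $1$ for Lemmas~\ref{lem:moment} and~\ref{lem:step} below. For $\eps>0$, let $\LL_\eps$ be the set of limit cycles such that
\begin{equation}\label{eq:class}
 |\rho(\gamma)|\le e^{-\eps\ell(\gamma)},\qquad
 \int_\gamma|\log\dist(\cdot,E)|^p\,ds\le\frac{\ell(\gamma)}{\eps}.
\end{equation}
As $\eps\to0$, these sets increase to the set of all limit cycles. Put $\LL_\eps(R)=\{\gamma\in\LL_\eps:\ell(\gamma)\le R\}$.

\begin{maintheorem}[Counting]\label{thm:count}
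For every sufficiently small $\eps>0$,
\[
 \#\LL_\eps(R)\sim\frac{e^R}{R}\qquad(R\to\infty).
\]
\end{maintheorem}

\begin{maintheorem}[Distribution]\label{thm:dist}
Let $\eps$ be as above, let $f$ be continuous on $\PP^2$, and let $\delta>0$. The proportion of cycles in $\LL_\eps(R)$ satisfying
\[
 \Big|\frac1{\ell(\gamma)}\int_\gamma f\,ds-\int f\,d\mu\Big|<\delta,
 \qquad
 \Big|\frac{\log|\rho(\gamma)|}{\ell(\gamma)}+\frac{d+2}{d-1}\Big|<\delta
\]
tends to $1$ as $R\to\infty$.
\end{maintheorem}

Let $\pi\colon Y\to M$ be the unit tangent bundle of the leaves.

\begin{maintheorem}[Mixing]\label{thm:mix}
There is exactly one probability measure $m$ on $Y$ invariant under both the geodesic flow and the unstable horocycle flow. It projects to $\mu$, and the geodesic flow is mixing for $m$.
\end{maintheorem}

\subsection{Extent of the results}

\emph{The count.} Theorem~\ref{thm:count} gives the lower bound $(1-o(1))e^R/R$ for the number of all limit cycles of length at most $R$. The upper bound concerns $\LL_\eps$ only. Since the asymptotic does not depend on $\eps$, the cycles gained by decreasing $\eps$ are negligible. We do not bound the cycles for which \eqref{eq:class} degenerates as the length grows, and we do not claim that the cycles lie on distinct leaves.

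\emph{The hypotheses.} No genericity is needed beyond the two conditions above. In particular, we do not assume that $\F$ has no exceptional minimal set. Foliations with an invariant line are not covered.

\subsection{Earlier work and proof strategy}

The results on complex limit cycles known to us are existence statements. Besides \cite{Il}, Goncharuk and Kudryashov \cite{GK} obtain infinitely many homologically independent cycles when the leaves are dense and some singularity is hyperbolic. The growth $e^R/R$ is the one Huber \cite{Hu} found for oriented closed geodesics on a compact hyperbolic surface.

For compact nonsingular laminations, the lift of a harmonic measure to the unit tangent bundle is due to Bakhtin and Mart\'inez \cite{BM}; see also \cite{BGM}. Contraction of holonomy along typical paths was proved in the transversely conformal case by Deroin and Kleptsyn \cite{DK}. In our singular setting, Nguy\^en \cite{Ng1,Ng2} proved that $\log\dist(\cdot,E)$ is $\mu$-integrable and computed the exponent $(d+2)/(d-1)$. Ivrii and Urba\'nski \cite{IU} prove mixing of a laminated geodesic flow in the different setting of inner functions.

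We deduce counting from mixing by the method of Margulis \cite{Ma}, with a nonuniform closing argument in the spirit of Katok \cite{Ka}. The reduction of mixing to an eigenfunction follows Babillot \cite{Bab}. Two further difficulties are specific to our setting.

First, geodesics on nearby leaves can be synchronized only if the differences between their Poincar\'e metrics are summable along an orbit. Lemma~\ref{lem:step} gives a logarithmic modulus of continuity with an exponent \emph{larger than one}, which is what summability requires. It sharpens the estimate of \cite{DNS14} in this respect. The proof compares nearby leaves in complex time, as in the flow-disc argument of \cite[Lemma~2.1]{Chen}. Homogeneous vector fields are used in a similar way by Alvarez and Deroin \cite{AD}.

Second, one must exclude that the flow is a constant-time suspension, as it is for the solenoid of $z\mapsto z^2$. If the support of $T$ contains a singular point, the local sectors rule this out. Otherwise we show that two leaves would approach each other faster than the geometry of $\PP^2$ allows.

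Sections~\ref{sec:measure} and~\ref{sec:stable} contain the common estimates. Theorem~\ref{thm:mix} is proved in Section~\ref{sec:mixing}, and Theorems~\ref{thm:count} and~\ref{thm:dist} in Section~\ref{sec:count}. Section~\ref{sec:open} lists open problems.

\section{The harmonic measure and its lift}\label{sec:measure}

The symbols $\Delta$ and $\nabla$ refer to the leafwise Poincar\'e metric. The letters $c,C$ denote positive constants. We use four known facts.

\begin{itemize}
\item[(F1)] The leaves are hyperbolic and their Poincar\'e metric is continuous on $M$. The ratio of Fubini--Study length to Poincar\'e length is comparable to $s(1+|\log s|)$, where $s=\dist(\cdot,E)$. See \cite{DNS14}, in particular Proposition~3.3.
\item[(F2)] The Nevanlinna currents of every leaf converge to a multiple of $T$, so every leaf accumulates on all of $\supp T$. The current $T$ gives no mass to a single leaf \cite{FS10,DNS22}.
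\item[(F3)] Finite harmonic measures on $M$ correspond bijectively to positive directed $dd^c$-closed currents \cite{DNS12}. Thus $\mu$ is the only probability measure with $\int\Delta f\,d\mu=0$ for all leafwise smooth $f$ with compact support in $M$.
\item[(F4)] There is a two-form $\theta$ with $L^2$ coefficients such that $T+\theta$ is closed \cite{FS05}. Hence $|\langle T,d\alpha\rangle|\le C\|d\alpha\|_{L^2}$ for smooth one-forms $\alpha$.
\end{itemize}

We identify $Y$ with the set of universal coverings $v\colon\HH\to L$ of leaves, so that $\pi(v)=v(i)$. Write $w=x+iy\in\HH$. The group $G=\mathrm{PSL}_2(\R)$ acts continuously on $Y$ by $vg=v\circ g$. Let $|g|$ be the distance from $g$ to the identity in a left-invariant metric. Put
\[
 a_t(w)=e^{-t}w,\qquad n_x(w)=w+x,\qquad \bar n_q(w)=\frac w{1+qw}.
\]
These give the geodesic flow and the unstable and stable horocycle flows. They satisfy $n_xa_t=a_tn_{e^tx}$ and $\bar n_qa_t=a_t\bar n_{e^{-t}q}$. Let $AN$ be the group generated by the $a_t$ and the $n_x$.

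Define $\F$ by a homogeneous vector field $V$ of degree $d$ on $\mathbb C^3$. Adding a multiple of the radial field, we arrange that $\operatorname{div}V=0$. Set
\[
 D([z])=-\log\frac{\|z\wedge V(z)\|}{\|z\|^{d+1}}=|\log\dist([z],E)|+O(1),
\]
and scale $V$ so that $D\ge1$. We also regard $D$ as a function on $Y$.

Each $v\in Y$ has a lift $Z\colon\HH\to\mathbb C^3\setminus\{0\}$ with $dZ=V(Z)\,d\xi$ for a holomorphic function $\xi$. We normalize by $\|Z(i)\|=1$, $\xi(i)=0$ and $\xi'(i)>0$. The vector $z(v)=Z(i)$ is then defined up to a $(d-1)$th root of unity, and it determines $v$. Put
\[
 u=u_v=(d+2)\log\|Z\|,\qquad b(v,t)=u_v(ie^{-t}),\qquad
 \eta=y\,|\xi'|\,\|Z\|^{d-1}.
\]
Then $b$ is an additive cocycle. The function $\eta$ descends to $M$, and $\eta e^{-D}$ is a constant multiple of the ratio in (F1). We have
\begin{equation}\label{eq:basic}
\begin{gathered}
 \eta\asymp D,\qquad |\nabla u|\le CD,\qquad |\nabla\log D|\le C,\\
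 \Delta u=c\,\eta^2e^{-2D},\qquad \Delta D\le C,\qquad y|\xi''/\xi'|\le CD.
\end{gathered}
\end{equation}
Indeed, the $\xi$-derivatives of $\log\|Z\|$ and $\log\|Z\wedge V(Z)\|$ are $O(\|Z\|^{d-1})$; for the second, use Euler's identity. The second function is subharmonic, which bounds $\Delta D$. Finally,
\begin{equation}\label{eq:xi}
 \log|\xi'|=\log\eta-\log y-(d-1)\log\|Z\|
\end{equation}
is harmonic and has oscillation $O(D)$ on unit discs.

Give the normal bundle the norm $|\det(z,V(z),\cdot)|/\|z\|^{d+2}$. The flow of $V$ preserves volume and $V$, and preserves the radial field modulo $V$. Therefore \emph{the holonomy from $v(i)$ to $v(w)$ has derivative of modulus $e^{-u_v(w)}$}.

The next lemma is a slight strengthening of the integrability theorem of \cite{Ng1}.

\begin{lemma}\label{lem:moment}
For all $p>1$ close enough to $1$, $\int D^p\,d\mu<\infty$.
\end{lemma}

\begin{proof}
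Consider a singular point in $\supp T$. Linearize $\F$ as $z_1\partial_1+\lambda z_2\partial_2$ on a large bidisc. The leaves of the unit bidisc outside the axes are parametrized by
\begin{equation}\label{eq:sector}
 \zeta\longmapsto(c_1e^{i\zeta},c_2e^{i\lambda\zeta}),\qquad |c_1|=|c_2|=1,
\end{equation}
on a fixed sector $Q$ of opening $\pi/\kappa$, with $\kappa>1$. Each of them accumulates on both axes. By (F2), some of them lie in $\supp T$.

Take a flow box around $(1,0)$, with transversal $\Sigma\subset\{z_1=1\}$. Choose a smooth two-form $\beta$ that is nonnegative, compactly supported and of integral one on each plaque. Then $\mathcal M(f)=\langle T,f\beta\rangle$ defines a finite measure on $\Sigma$, where $f$ is extended as a constant on plaques.

Let $g$ be a holonomy map between open subsets of $\Sigma$. For $f$ supported in a fixed compact subset of its domain,
\begin{equation}\label{eq:almostinv}
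 |\mathcal M(f\circ g^{-1})-\mathcal M(f)|\le C_g\|df\|_{L^2}.
\end{equation}
To see this, subdivide the path. It then suffices to replace $\beta$ by another such form within one flow box. Along plaques, their difference is the differential of a smooth one-form $\alpha$ with compact support in the leaf direction. The change is therefore $\langle T,d(f\alpha)\rangle$, and (F4) applies.

Let $g_0$ be the linear contraction given by holonomy around the circle $|z_1|=1$. By (F2), the leaf containing the axis $z_2=0$ meets $\Sigma\setminus\{0\}$. This gives a holonomy germ $g_1$ with $g_1(0)\ne0$. For large $S$, take $f\ge0$ equal to $1$ on $|z_2|\le e^{-2S}$ and to $0$ on $|z_2|\ge e^{-S}$, with $\|df\|_{L^2}^2\le C/S$. The functions $f\circ(g_0^jg_1)^{-1}$ have disjoint supports and equal Dirichlet norms. Summing over $j<n$ and using \eqref{eq:almostinv}, we get $n\mathcal M(f)\le C+Cn^2S^{-1/2}$. The choice $n\approx S^{1/4}$ gives
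\begin{equation}\label{eq:tail}
 \mathcal M\{|z_2|\le e^{-2S}\}\le CS^{-1/4}.
\end{equation}
The same estimate holds at the other axis.

On the bidisc write $T=\int H_c[Q_c]\,d\nu(c)$, where $Q_c$ is the leaf \eqref{eq:sector} and $H_c$ is positive and harmonic near $\overline Q$. Harnack's inequality and \eqref{eq:tail} give
\[
 \int d\nu(c)\int_{\partial Q\cap\{|\zeta|>S\}}H_c\,|d\zeta|\le CS^{-1/4}.
\]
On $Q$ we have $D\asymp1+\dist(\zeta,\partial Q)$, and the Poincar\'e metric is comparable to $|d\zeta|/D$. Since $\mu$ is finite, almost every $H_c$ is the Poisson integral of its boundary values: the additional term $\im\zeta^\kappa$ (after a rotation) would have infinite mass. By homogeneity, the Poisson kernel $P$ of $Q$ satisfies
\[
 \int_QP(\zeta,\zeta_0)\dist(\zeta,\partial Q)^{p-2}\,d^2\zeta=C|\zeta_0|^{p-1}.
\]
This integral converges near $\zeta_0$ because $p>1$, and at infinity when $p<\kappa$. Hence the integral of $D^p$ over the bidisc is at most $C\int d\nu\int_{\partial Q}H_c|\zeta|^{p-1}|d\zeta|$. This is finite for $p<\min(\kappa,5/4)$.
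\end{proof}

Put $\chi=(d+2)/(d-1)>1$. Call $v\in Y$ \emph{regular} if $b(v,t)/t\to\chi$ as $t\to\infty$ and the averages $\frac1n\sum_{j<n}D(va_j)^p$ are bounded. By \eqref{eq:basic}, regularity is preserved by $a_t$ and $\bar n_q$.

\begin{lemma}\label{lem:m}
There is exactly one $AN$-invariant probability measure $m$ on $Y$. It projects to $\mu$ and is ergodic for $a_t$. Moreover $\int b(\cdot,1)\,dm=\chi$, so $m$-almost every vector is regular.
\end{lemma}

\begin{proof}
If $\mathsf A$ and $\mathsf N$ generate $a_t$ and $n_x$, then $(\Delta f)\circ\pi=(\mathsf N^2+\mathsf A^2+\mathsf A)(f\circ\pi)$. By (F3), every $AN$-invariant probability measure projects to $\mu$.

For existence, let $m_0$ be the lift of $\mu$ that is uniform on the fibres of $\pi$, and let $m_t$ be its image under $a_t$. For $f\in C_c^\infty(M)$, let $f_t$ be the mean of $f$ on leafwise circles of radius $t$. It has compact support by \eqref{eq:basic}, and $(\partial_t^2+\coth t\,\partial_t)f_t=\Delta f_t$. Hence $\int f_t\,d\mu$ is constant, so $\pi_*m_t=\mu$ and the family $(m_t)$ is tight. The measure $m_t$ is invariant under $a_{-t}\mathrm{SO}(2)a_t$, and these groups converge to $\{n_x\}$. Any limit of Ces\`aro means of $m_t$ is therefore $AN$-invariant.

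Let $m'$ be an $AN$-ergodic invariant probability measure. Since $a_tn_xa_{-t}\to1$, an $a_t$-invariant $L^2$ function is $n_x$-invariant. So $m'$ is ergodic for $a_t$. For $m'$-almost every $v$, almost every $vn_x$ is generic for $m'$. Genericity depends only on the forward endpoint of the geodesic in the universal cover. Thus, at $\mu$-almost every point, almost every direction is generic for $m'$. This determines $m'$ and proves uniqueness.

Finally, put $J(w)=\int(\xi_v''/\xi_v')(w)\,dm(v)$. This is holomorphic, by \eqref{eq:basic} and Lemma~\ref{lem:moment}. Invariance under $AN$ gives $yJ(w)=J(i)$, so $J=0$. Take the difference of \eqref{eq:xi} at $i/e$ and $i$, and integrate against $m$. The terms $\log|\xi'|$ and $\log\eta$ contribute zero, and we obtain $\int b(\cdot,1)\,dm=\chi$.
\end{proof}

\section{Stable manifolds of the geodesic flow}\label{sec:stable}

Let $z=z(v)$. Let $\mathbf n$ be orthogonal to $z$ and $V(z)$, with $\det(z,V(z),\mathbf n)=1$; then $\|\mathbf n\|=e^{D(v)}$. For small $s\in\mathbb C$, define $v[s]\in Y$ by
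\[
 z(v[s])=(z+s\mathbf n)/\|z+s\mathbf n\|.
\]
The ambiguity in $z(v)$ only rotates $s$. The base points of the $v[s]$ fill a complex disc orthogonal to the leaf. Near $(0,1)$, the map $(s,g)\mapsto v[s]g$ is a homeomorphism onto a neighbourhood of $v$, which we call a flow box.

A \emph{lift} of a path $g_t$ in $G$ is a continuous solution $(s_t,\Gamma_t)$ of $v[s]\Gamma_t=(vg_t)[s_t]$, with $s_t$ in the flow box at $vg_t$. A lift is determined by its initial value.

\begin{lemma}\label{lem:step}
Fix a closed ball in $G$ containing all $a_t$ and $n_x$ with $|t|,|x|\le2$. There are $\alpha>1$ and $C_0$ such that, for $v\in Y$, $g$ in this ball and $|s|\le e^{-2C_0D(v)}$,
\[
 v[s]\,g\,k=(vg)[h(s)],\qquad
 |k|\le C_0\Big(\frac{D(v)}{\log(1/|s|)}\Big)^{\alpha}.
\]
Here $k$ and $h$ are continuous in $(s,g)$, and $h$ is the holonomy map. We have $|h'(0)|=e^{-u_v(g(i))}$, and both $h'(s)/h'(0)$ and $h(s)/(sh'(0))$ are within $e^{C_0D(v)}|s|$ of $1$.
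\end{lemma}

From now on we require $p\le\alpha$.

\begin{proof}
Write $D=D(v)$, and let $S$ be a large multiple of $D$.

\emph{A large star-shaped domain.} Let $B$ be the set of $w\in\HH$ such that the integral of $\eta$ along the geodesic segment $[i,w]$ is less than $S$. By \eqref{eq:basic}, $B$ is relatively compact and contains the disc about $i$ of radius $n_0=L^{-1}\log(S/D)-C$, for some constant $L$. Identify $(\HH,i)$ with $(\mathbb D,0)$. Let $F\colon\mathbb D\to B$ be the Riemann map with $F(0)=0$ and $F'(0)>0$. We claim that
\begin{equation}\label{eq:radius}
 -\log F'(0)\le C(D/S)^\alpha,\qquad\alpha=1+1/(2L).
\end{equation}

The left side is the value at $0$ of the harmonic function on $B$ with boundary values $-\log|\zeta|$. Take a maximal $1$-separated subset $\{\zeta_j\}$ of $\partial B$. This harmonic function is dominated by $C\sum_j(1-|\zeta_j|)\mathcal G(\cdot,\zeta_j)$, where $\mathcal G$ is the Green function of $\mathbb D$. Hence
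\[
 -\log F'(0)\le C\sum_{n\ge n_0-1}N_ne^{-2n},
\]
where $N_n$ counts the $\zeta_j$ at distance between $n$ and $n+1$ from $0$.

Each such $\zeta_j$ gives an arc of directions, of length $e^{-n}$, along which the integral of the function $D(\cdot)$ up to radius $n+1$ is at least $cS$. These arcs have bounded overlap. By the bound on $\Delta D$ in \eqref{eq:basic}, the mean of $D(\cdot)$ on the circle of radius $t$ is at most $D+Ct$. Therefore $N_ne^{-n}S\le Cn^2D$, and \eqref{eq:radius} follows.

\emph{Comparison in complex time.} Take $S=\log(1/|s|)/C_1$, with $C_1$ large and $C_0$ much larger. Solve $d\tilde Z=V(\tilde Z)\,d\xi$ along the geodesics issued from $i$, with $\tilde Z(i)=z+s\mathbf n$. By Gronwall's inequality, $\|\tilde Z-Z\|/\|Z\|$ grows at most like $\exp(C\int\eta)$. So $\tilde Z$ is defined and holomorphic on $B$, and it projects into the leaf of $v[s]$.

Write $[\tilde Z]=v[s]\circ f$, where $f\colon B\to\HH$ and $f(i)=i$. Then
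\[
 f'(i)=\|z+s\mathbf n\|^{d-1}\eta(v)/\eta(v[s]).
\]
The Schwarz lemma for $f\circ F$ gives $f'(i)\le1+C(D/S)^\alpha$. Exchanging $v$ and $v[s]$ gives $f'(i)\ge1-C(D/S)^\alpha$.

A self-map of $\mathbb D$ that fixes $0$ with derivative $1-\varepsilon$ is $O(\varepsilon)$-close to the identity on compact sets. Apply this to $F$ and to $f\circ F$. It follows that $f$ is $O((D/S)^\alpha)$-close to the identity on compact sets, together with its derivative. So $f$ sends the unit vector represented by $g$ to the direction of $gk_1$, with $|k_1|\le C(D/S)^\alpha$.

\emph{Return to the transversal.} The vectors $z(v[s]gk_1)$ and $z(vg)$ are obtained from $\tilde Z(g(i))$ and $Z(g(i))$ by normalizing and multiplying by the same phase. Their distance is thus at most $e^{CD}|s|$. At $z(vg)$, the transversal, the flow of $V$ and scalar multiplication give holomorphic coordinates, with all constants bounded by $e^{CD}$. Using also the last estimate in \eqref{eq:basic}, we get
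\[
 v[s]gk_1k_2=(vg)[h(s)],\qquad |k_2|+|h(s)|\le e^{CD}|s|,
\]
with $h$ holomorphic. The value of $|h'(0)|$ was computed in Section~\ref{sec:measure}, and the remaining bounds follow from Cauchy's estimates.
\end{proof}

Fix $\eps\in(0,1/2)$. Let $\Lambda_K$ be the compact set of $v\in Y$ such that, for all integers $n\ge0$,
\begin{equation}\label{eq:good}
 b(v,n)\ge\eps n/2-K,\qquad\sum_{j=0}^nD(va_j)^p\le K(n+1).
\end{equation}
Every regular vector lies in some $\Lambda_K$. Call $v$ and $\tilde v$ \emph{asymptotic} if $f(va_t)-f(\tilde va_t)\to0$ for all $f\in C_c(Y)$.

\begin{lemma}\label{lem:shadow}
Given $K$ and $\delta>0$, there is $s_0>0$ with the following property. For $v\in\Lambda_K$ and $|s|\le s_0$, the path $a_t$, $t\ge0$, has a lift $v[s]\Gamma_t=(va_t)[s_t]$, continuous in $(s,t)$, such that:
\begin{itemize}
\item[(a)] $|s_t|\le\delta e^{-\eps t/4}$ and $D(va_t)\le\delta\log(1/|s_t|)$, and the derivative of $s\mapsto s_t$ has modulus within a factor $2$ of $e^{-b(v,t)}$;
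\item[(b)] $\Gamma_t=n_{x_t}a_{t+\theta_t}\bar n_{q_t}$, with $|x_t|,|\theta_t|,|q_t|\le\delta$;
\item[(c)] $x_t$ and $\theta_t$ have limits $x$ and $\theta$, and $|\Gamma_t^{-1}n_xa_{t+\theta}|$ is at most $\delta$ and tends to $0$.
\end{itemize}
The vector $v[s]n_xa_\theta$ is asymptotic to $v$. It is regular if $v$ is.
\end{lemma}

\begin{proof}
Put $D_j=D(va_j)\le(K(j+1))^{1/p}$ and $S=\log(1/|s|)$. For large $S$, induction with Lemma~\ref{lem:step} gives $|s_j|\le2e^{K-S-\eps j/2}$. Indeed, this bound makes $\sum_je^{2C_0D_j}|s_j|$ small, so the lemma applies at each step and the total distortion is small. This proves (a).

We have $\Gamma_{j+1}=\Gamma_ja_1k_j$. Summation by parts in \eqref{eq:good} gives
\[
 \sum_j|k_j|\le C\sum_j\Big(\frac{D_j}{j+S}\Big)^p\le CKS^{1-p},
\]
with $C$ depending on $\eps$. For $|q|\le1$ and small $k$,
\[
 \bar n_qa_1k=a_1n_{x'}a_{\theta'}\bar n_{q'},\qquad
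 |x'|+|\theta'|\le C|k|,\quad|q'|\le|q|/e+C|k|.
\]
Therefore
\[
 |x_{j+1}-x_j|\le Ce^{-j}|k_j|,\quad|\theta_{j+1}-\theta_j|\le C|k_j|,\quad
 |q_{j+1}|\le|q_j|/e+C|k_j|.
\]
This proves (b) and (c), and asymptoticity follows. Noninteger times require one more application of Lemma~\ref{lem:step}.

Along the two asymptotic orbits the values of $D$ are comparable. By (a) and \eqref{eq:basic}, the cocycles $b$ differ by $O(D(va_t))=o(t)$. So regularity is preserved.
\end{proof}

\begin{lemma}\label{lem:ac}
Let $\mathcal X\subset\R$ be a bounded Borel set such that $vn_x$ is regular and lies in $\Lambda_K$ for all $x\in\mathcal X$. Let $\delta>0$. If $\tilde v$ is close enough to $v$, there are a bi-Lipschitz map $\phi\colon\mathcal X\to\R$ and a function $\beta\colon\mathcal X\to[-\delta,\delta]$ such that $\tilde vn_{\phi(x)}a_{\beta(x)}$ is regular and asymptotic to $vn_x$.
\end{lemma}

\begin{proof}
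We may assume $\delta$ small. Write $\tilde vn_x=(vn_x)[s]k$, with $s$ and $k$ small. Lemma~\ref{lem:shadow} gives a vector $\tilde vn_{\phi(x)}a_{\beta(x)}\bar n_q$ asymptotic to $vn_x$, with $\phi(x)-x$, $\beta(x)$ and $q$ small. The factor $\bar n_q$ may be dropped. By (c), the lift of $n_xa_t$ to the leaf of $\tilde v$ is $n_{\phi(x)}a_t\,O(\delta)$.

Let $x_1,x_2\in\mathcal X$, with $|x_2-x_1|=e^{-t}\le1$. For $\tau\le t$ we have $n_{x_2}a_\tau=n_{x_1}a_\tau n_{\pm e^{\tau-t}}$. By (a), Lemma~\ref{lem:step} applies to the last factor. It turns the lift for $x_1$ into a lift for $x_2$, which by uniqueness is the one above. At $\tau=t$ we obtain
\[
 n_{\phi(x_2)}a_t=n_{\phi(x_1)}a_t\,O(\delta)\,n_{\pm1}\,O(\delta).
\]
Thus $e^t|\phi(x_2)-\phi(x_1)|=1+O(\delta)$. For $|x_2-x_1|>1$, it suffices that $\phi(x)-x$ is small.
\end{proof}

Apply this lemma at a vector $v_1\in\supp m$ for which almost every $v_1n_x$ is regular. By (F2), every leaf has unit vectors arbitrarily close to $v_1$. Since regularity depends only on the forward endpoint, we conclude that
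\begin{equation}\label{eq:everyleaf}
 \text{for every $v\in Y$, the set $\{x:vn_x\text{ is regular}\}$ has positive measure.}
\end{equation}

\section{Mixing}\label{sec:mixing}

Put $\Omega=\supp m$. This set is $AN$-invariant, and $\pi(\Omega)=\supp\mu$.

\begin{lemma}\label{lem:eigen}
Suppose that $a_t$ is not mixing. Then there are $\varpi>0$ and a continuous map $\vartheta\colon\Omega\to\R/\varpi\mathbb Z$ with
\[
 \vartheta(vn_xa_t)=\vartheta(v)+t.
\]
Moreover, if $v$ and $vg$ lie in $\Omega$, then $g\in AN$.
\end{lemma}

\begin{proof}
There are $f\in C_c(Y)$, Lipschitz along the flow, and $t_j\to\infty$ such that $f(\cdot\,a_{t_j})$ converges weakly in $L^2(m)$ to a nonconstant function $\psi$.

This function is $n_x$-invariant. Indeed, let $f_1$ be orthogonal to the $n_x$-invariant functions. The average of $f_1(\cdot\,n_xa_t)$ over $|x|\le\varepsilon$ has the same norm as the average of $f_1(\cdot\,n_x)$ over $|x|\le\varepsilon e^t$. This norm tends to $0$ by the mean ergodic theorem. Letting $\varepsilon\to0$ shows that $f_1(\cdot\,a_t)\to0$ weakly.

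By the Banach--Saks theorem, a sequence of Ces\`aro means of a subsequence of $f(\cdot\,a_{t_j})$ converges to $\psi$ almost everywhere. Define $\psi$ everywhere as the upper limit of these means, and put $F_v(t)=\psi(va_t)$. The functions $F_v$ are uniformly Lipschitz, and $F_v=F_{\tilde v}$ when $v$ and $\tilde v$ are asymptotic. For $v$ in a set $Y_0$ of full measure, $F_{vn_x}=F_v$ for almost every $x$.

Let $v\in\Omega$, and let $\tilde v\to v$ in $Y_0$. Lemma~\ref{lem:ac} gives $F_{vn_x}=F_{\tilde v}(\cdot+\beta(x))$ for almost every $x\in\mathcal X$, with $\beta\to0$. In view of \eqref{eq:everyleaf}, the functions $F_{\tilde v}$ converge uniformly to a function $\Phi_v$, and
\begin{equation}\label{eq:Phi}
 F_{vn_x}=\Phi_v\quad\text{for almost every $x$ such that $vn_x$ is regular.}
\end{equation}
Hence $\Phi_{vn_xa_t}=\Phi_v(\cdot+t)$. By Lemma~\ref{lem:ac} again, for $\tilde v\in\Omega$ near $v$ the function $\Phi_{\tilde v}$ is a translate of $\Phi_v$, by an amount that tends to $0$ as $\tilde v\to v$.

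The flow has a dense orbit in $\Omega$, so all $\Phi_v$ are translates of one function $\Phi$. It is not constant, because $m$ is ergodic and $\psi$ is not constant. By recurrence it is periodic. Let $\varpi$ be its least period, and define $\vartheta$ by $\Phi_v=\Phi(\cdot+\vartheta(v))$.

Suppose now that $v,vg\in\Omega$ and $g\notin AN$. For all but one $x$ we can write $n_x=g\,n_{x'}a_{\beta(x)}\bar n_q$, where $x'=g^{-1}(x)$ and $\beta=-\log(g^{-1})'$. By \eqref{eq:everyleaf} and \eqref{eq:Phi}, $\vartheta(v)=\vartheta(vg)+\beta(x)$ on a set of positive measure. But $\beta$ takes each value at most twice, a contradiction.
\end{proof}

In the next two lemmas we suppose that $a_t$ is not mixing. Then $\pi\colon\Omega\to\supp\mu$ is a homeomorphism, and we regard $\vartheta$ as a function on $\supp\mu$. Uniformize each leaf in $\supp\mu$ by an element of $\Omega$. In this coordinate the deck transformations are affine, $\Omega$ consists of the downward vertical vectors, and $\vartheta=\mathrm{const}-\log y$. The leafwise form $d\log y$ is continuous on $\supp\mu$.

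\begin{lemma}\label{lem:singular}
The support of $T$ contains no singular point.
\end{lemma}

\begin{proof}
Otherwise $\supp\mu$ contains a sector \eqref{eq:sector}, and hence both local separatrices. Lifting the sector to $\HH$ makes $y$ a positive harmonic function on $Q$. We may suppose that $z_2\to0$ along the sequence $\zeta+2\pi n$. Put $y_n(\zeta)=y(\zeta+2\pi n)$.

Let $w_\infty$ be a lift of $\zeta\mapsto(c_1e^{i\zeta},0)$, defined on the upper half-plane, and let $y_\infty=\im w_\infty$. By continuity, $d\log y_n\to d\log y_\infty$ locally uniformly. The loop around the puncture of the separatrix has nontrivial holonomy, and by (F1) it has arbitrarily short representatives. Its deck transformation is therefore a nontrivial translation:
\[
 w_\infty(\zeta+2\pi)=w_\infty(\zeta)+\tau,\qquad\tau\in\R\setminus\{0\}.
\]
So $y_\infty$ is $2\pi$-periodic, and its mean over a period is $(\tau/2\pi)\im\zeta+\mathrm{const}$. In particular, $y_\infty$ is unbounded as $\im\zeta\to\infty$.

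Periodicity gives $\log y_{n+1}-\log y_n\to0$. Continuity of $\vartheta$ shows that $\log y_n$ converges modulo $\varpi$. Hence $\log y_n$ converges, and $y_n$ tends to a positive multiple of $y_\infty$. Thus $y$ is bounded on every ray in $Q$ parallel to this side. The same holds for the other side.

On a translate of $Q$ lying inside $Q$, the function $y$ is then the sum of a bounded function and a multiple of $\im\zeta^\kappa$, in suitable affine coordinates. Since $\kappa>1$, the latter is unbounded on rays parallel to the sides, so the multiple is zero. Therefore $y$ is bounded on this translate, and $y_\infty$ is bounded on a half-plane. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:compact}
The set $\Omega$ is not compact.
\end{lemma}

\begin{proof}
Suppose that it is. For $v\in\Omega$, \eqref{eq:basic} gives $|\nabla u|\le L$ and $\Delta u\ge c$, with uniform constants.

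\emph{Holonomy does not expand exponentially.} We claim that, for every $\varepsilon>0$,
\begin{equation}\label{eq:noexp}
 b(v,t)\ge-\varepsilon t-C_\varepsilon\qquad(v\in\Omega,\ t\ge0).
\end{equation}
If not, choose long orbit segments and times at which $b(v,t)+\varepsilon t$ is minimal on them. In the limit we obtain $v\in\Omega$ with $b(v,-t)\ge\varepsilon t$ for all $t\ge0$. By Lemma~\ref{lem:step}, holonomy along this backward ray contracts a fixed disc exponentially.

Lift the ray to the leaf of a nearby $\tilde v\in\Omega$. Since $\Omega$ is a continuous section, the lifted curve makes a small angle with the upward vertical. It therefore stays at bounded distance from the backward ray of $\tilde v$, and $b(\tilde v,-t)\to+\infty$. But $b(\tilde v,-t)/t\to-\chi$ almost everywhere. This proves \eqref{eq:noexp}.

\emph{A large deviation bound.} For small $\kappa_1>0$ we have $\Delta e^{-\kappa_1u}\le-ce^{-\kappa_1u}$. The circle means $\bar f(t)$ of $e^{-\kappa_1u}$ then decrease and satisfy $\bar f'\le-c\tanh(t/2)\bar f$. Comparing horocyclic arcs with circles, we get $c_1>0$ such that
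\begin{equation}\label{eq:ld}
 \int_{-2}^2e^{-\kappa_1u(x+iy)}\,dx\le Cy^{c_1}\qquad(0<y\le1).
\end{equation}

\emph{Projection to a nearby leaf.} Fix $v\in\Omega$. By (F2), there are arbitrarily small $s\ne0$ with $\pi(v[s])\in\supp\mu$. Choose $\tilde v\in\Omega$ on that plaque, close to $v$, with $\vartheta(\tilde v)=\vartheta(v)$. Put $\delta=|s|$ and $\Theta(w)=\delta e^{-u_v(w)}$. Fix an integer $n>L+2$, then a small $\varepsilon>0$, and let
\[
 \mathcal X=\{x\in[-2,2]:\Theta(x+iy)\le\delta^{1/2}y^\varepsilon\text{ for }0<y\le1\}.
\]
By \eqref{eq:noexp}, the inequality can fail only for $y\le C\delta^{1/(4\varepsilon)}$. Apply \eqref{eq:ld} and Markov's inequality at the dyadic heights in this range. If $\varepsilon$, and then $\delta$, are small enough, we obtain
\[
 |[-2,2]\setminus\mathcal X|\le C\delta^{c_1/(8\varepsilon)}\le\delta^n.
\]

Consider the Lipschitz domain
\[
 \mathcal D=\{x+iy:|x|<1,\ \dist(x,\mathcal X)<y<1\}.
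\]
On it, $\Theta\le C\delta^{1/2}y^\varepsilon$. Applying Lemma~\ref{lem:step} down the vertical lines, we get a smooth map $F\colon\mathcal D\to\HH$ such that $\tilde v(F(w))$ lies on the orthogonal transversal at $v(w)$, at distance comparable to $\Theta(w)$. In a flow box this projection is $O(\Theta)$-close to a holomorphic map in the $C^1$ norm. So $|\bar\partial F|\le C\Theta|\partial F|$.

Write $o(1)$ for quantities that tend to $0$ with $\Theta(w)$. Continuity of the metric and of the section $\Omega$ gives $dF=(\im F/y)(\mathrm{Id}+o(1))$. Continuity of $\vartheta$ gives $\log(\im F/y)=o(1)$ modulo $\varpi$, and hence in $\R$, since $\mathcal D$ is connected. Thus $f=F-\mathrm{id}$ satisfies
\[
 df=o(1),\qquad\im f=o(1)\,y,\qquad|\bar\partial f|\le C\Theta.
\]
On the lower boundary of $\mathcal D$, the function $f$ is Lipschitz. At almost every point of $\mathcal X$ it is real and has derivative zero. Replacing $\tilde v$ by some $\tilde vn_{x_0}$, we may therefore assume that $|f|\le C\delta^n$ on the whole lower boundary.

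\emph{The two leaves are too close.} Fix $\varrho>0$, and let $B$ be the hyperbolic disc with centre $i\delta$ and radius $\varrho$. For $w\in B$, apply the Cauchy--Pompeiu formula on $\mathcal D$ to $f(\zeta)(w-\bar w)^n(\zeta-\bar w)^{-n}$. For small $\delta$ it gives
\[
 |f(w)|\le C\delta^n+Cy^n+
 C\int_{\mathcal D}\frac{y^n\,\Theta(\zeta)}{|\zeta-w|\,|\zeta-\bar w|^n}\,d^2\zeta.
\]
Join $w$ to $\zeta$ by going up to the height $|\zeta-\bar w|$, then across, then down. The bound $|\nabla u|\le L$ and \eqref{eq:noexp} give
\[
 \Theta(\zeta)\le C\,\Theta(w)\Big(\frac{|\zeta-\bar w|}y\Big)^L
 \Big(\frac{|\zeta-\bar w|}{\im\zeta}\Big)^{1/2}.
\]
The integral is therefore at most $Cy\Theta(w)$. Also $y\Theta(w)\ge c_\varrho\delta^{L+2}$, so the other two terms are negligible as $\delta\to0$.

Thus $F(w)$ is within hyperbolic distance $C\Theta(w)$ of $w$. Since the two plaques are at distance comparable to $\Theta(w)$, we have
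\[
 \dist(v(w),\tilde v(w))\asymp\Theta(w)\qquad(w\in B).
\]
The constants do not depend on $\varrho$, provided $\delta$ is small in terms of $\varrho$. For such $\delta$, the oscillation of $u_{\tilde v}-u_v$ on $B$ is at most $1$.

Let $Z$ and $\tilde Z$ be the lifts of $v$ and $\tilde v$. The distance in $\PP^2$ is comparable to $\|Z\wedge\tilde Z\|/(\|Z\|\|\tilde Z\|)$. Consequently
\[
 \Xi=\log\|Z\wedge\tilde Z\|+\frac d{d+2}\,u_v
\]
has oscillation at most $C$ on $B$, with $C$ independent of $\varrho$. The first term is subharmonic, so $\Delta\Xi\ge c$. The mean of $\Xi$ on $\partial B$ then exceeds its central value by at least $c\varrho-C$. This is impossible for large $\varrho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Lemma~\ref{lem:m} gives existence, uniqueness and the projection. If the flow were not mixing, Lemma~\ref{lem:singular} would make $\Omega$ compact, contrary to Lemma~\ref{lem:compact}.
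\end{proof}

\section{Counting limit cycles}\label{sec:count}

A limit cycle $\gamma$ is a closed orbit of $a_t$. Let $m_\gamma$ be the invariant probability measure on it. For $\gamma\in\LL_\eps$,
\[
 \int b(\cdot,1)\,dm_\gamma=-\frac{\log|\rho(\gamma)|}{\ell(\gamma)}\ge\eps,
 \qquad\int D^p\,dm_\gamma\le C/\eps.
\]

\begin{lemma}\label{lem:pliss}
\textup{(a)} There are $K$ and $c>0$ such that $m_\gamma(\Lambda_K)\ge c$ for all $\gamma\in\LL_\eps$.

\textup{(b)} Given $\delta>0$, there is $K$ such that $m_\gamma(\Lambda_K)\ge1-\delta$ and $|\int b(\cdot,1)\,dm_\gamma-\chi|<\delta$ whenever $\gamma\in\LL_\eps$ and $m_\gamma$ is weakly close enough to $m$.
\end{lemma}

\begin{proof}
By the maximal inequality, the second condition in \eqref{eq:good} fails on a set of $m_\gamma$-measure at most $C/(\eps K)$.

Let $W$ be the set where $b(v,n)\ge\eps n/2$ for all $n$. The maximal ergodic theorem gives $\int_Wb(\cdot,1)\,dm_\gamma\ge\eps/2$. Since $|b(\cdot,1)|\le CD$, H\"older's inequality bounds $m_\gamma(W)$ from below. This proves (a).

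For (b), choose $n$ such that $\int|b(\cdot,n)/n-\chi|\,dm$ is small. The integrand is continuous and $O(D)$, and the $p$th moments of $D$ are bounded. So the integral against $m_\gamma$ is also small when $m_\gamma$ is close to $m$. This gives the second assertion. By the maximal inequality for $a_n$, we have $b(v,jn)\ge jn/2$ for all $j$, outside a set of small measure. At intermediate times the error is $O(D(va_{jn}))$, which is $O(j^{1/p})$ under the second condition in \eqref{eq:good}. Increasing $K$ absorbs it.
\end{proof}

\emph{Boxes and passages.} Fix $v_0\in Y$ and a small $r>0$. For $U\subset\{|\sigma|<r\}$ put
\begin{align*}
 \mathcal S(U)&=\{v_0[\sigma]\bar n_q:\sigma\in U,\ |q|<r\},\\
 \mathcal B(U)&=\{vn_xa_\tau:v\in\mathcal S(U),\ |x|<r,\ 0\le\tau<r\}.
\end{align*}
In these coordinates, $AN$-invariance gives $m=\nu\otimes dx\,d\tau$, for a measure $\nu$ in the variables $(\sigma,q)$.

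A \emph{passage} through $\mathcal B(U)$ is a pair $(v_*,\ell)$ such that $v_*\in\mathcal B(U)$ has coordinate $\tau=0$ and $v_*a_\ell=v_*$. It is \emph{good} if $v_*a_\tau\in\Lambda_K$ for some $\tau\in[0,r)$. A cycle $\gamma$ has exactly $\ell(\gamma)m_\gamma(\mathcal B(U))/r$ passages with $\ell=\ell(\gamma)$.

A \emph{branch} over a disc is a continuous family $(\Gamma(\sigma),h(\sigma))$ with
\[
 v_0[\sigma]\Gamma(\sigma)=v_0[h(\sigma)].
\]
By the flow box property, two branches that agree at one point agree on the whole disc.

\begin{lemma}\label{lem:branch}
Given $K$ and $\delta\in(0,r^3)$, there is $\varrho>0$ such that the following holds for large $t$. Let $v=v_0[\sigma_0]g\in\Lambda_K$ and $va_t=v_0[\sigma_1]g'$, with $\sigma_0,\sigma_1,g,g'$ of size $O(r)$. Then there is a branch over $|\sigma-\sigma_0|<\varrho$ with $\Gamma(\sigma_0)=ga_tg'^{-1}$ and
\[
 \Gamma(\sigma)=g\,k\,a_t\,k'g'^{-1},\qquad|k|,|k'|\le\delta.
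\]
The map $h$ is holomorphic, $|h-\sigma_1|\le e^{-ct}$, and $|h'|\asymp e^{-b(v,t)}$.

Suppose moreover that $\Gamma(\sigma)=g_1a_{t'}g_2^{-1}$, with $g_1,g_2$ of size $O(r)$. Then the orbit of $v_0[\sigma]g_1$ \emph{follows} that of $v$: for $0\le\tau\le t$,
\[
 v_0[\sigma]g_1a_\tau=(va_\tau)[s]\,O(r),\qquad D(va_\tau)\le\delta\log(1/|s|).
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:shadow}, and use local holonomy to pass from the transversals at $v$ and $va_t$ to the one at $v_0$. This gives the first paragraph. For the second, use Lemma~\ref{lem:shadow}(c). Two long geodesic segments in $\HH$ whose endpoints are $O(r)$-close stay $O(r)$-close in the unit tangent bundle.
\end{proof}

Along two orbits that follow each other, the values of $D$ agree within a factor $2$. The values of a fixed $f\in C_c(Y)$ differ by an amount that tends to $0$ with $r$.

\emph{Coordinates of a branch.} Write $\Gamma(\sigma)=n_Xa_L\bar n_{-Q}$. The numbers $X,L,Q$ vary by $O(\delta)$ along the branch. For each $|q|\le2r$, a matrix multiplication gives $\Gamma(\sigma)=\bar n_qn_xa_t\bar n_{-q'}$, where
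\begin{equation}\label{eq:coord}
 x=X+O(r^3),\qquad t=L+O(r^2),\qquad q'=Q+O(e^{-L}).
\end{equation}
The implied constants are absolute. There is also a unique representation
\[
 \Gamma(\sigma)=(\bar n_qn_x)\,a_\ell\,(\bar n_qn_x)^{-1}
\]
with $q$ and $x$ small, and $(x,\ell,q)$ satisfies the same estimates as $(x,t,q')$.

Let $U$ have diameter less than $\varrho/4$. We consider branches over a fixed disc of radius $\varrho/2$ centred in $U$. Each good passage through $\mathcal B(U)$ with large $\ell$ determines such a branch. Conversely, if $h$ has a fixed point $\sigma_*$, the last representation gives the periodic vector $v_0[\sigma_*]\bar n_qn_x$, of period $\ell$. Since $h$ is a contraction, \emph{distinct good passages give distinct branches}.

\emph{Cells.} Let $R$ be large, and take a branch with $|L-R|\le2r$. For $v=v_0[\sigma]\bar n_q\in\mathcal S(U)$, we have $vn_xa_t=v_0[h(\sigma)]\bar n_{q'}$, with $(x,t,q')$ as in \eqref{eq:coord}. The \emph{cell} of the branch at $v$ is the rectangle
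\[
 \{(x_1,\tau_1):|x_1-x|<\delta e^{-t},\ 0\le\tau_1-(t-R)<\delta\}.
\]
Its area is $(1+O(r))\,2\delta^2e^{-R}$. For $(x_1,\tau_1)$ in the cell,
\begin{equation}\label{eq:cell}
 vn_{x_1}a_{\tau_1}a_R=v_0[h(\sigma)]\bar n_{q'}n_{x_2}a_{\tau_2},
 \qquad|x_2|<\delta,\quad0\le\tau_2<\delta.
\end{equation}
The box coordinates of this vector determine $\Gamma(\sigma)$. Hence \emph{distinct branches have disjoint cells}. By Lemma~\ref{lem:branch}, the orbit of $vn_{x_1}a_{\tau_1}$ follows the orbit that defines the branch.

\begin{lemma}\label{lem:coarse}
The sets $\LL_\eps(R)$ are finite, and $\#\LL_\eps(R)=O(e^R/R)$. For each weak neighbourhood $\mathcal U$ of $m$, only $o(e^R/R)$ cycles in $\LL_\eps(R)$ have $m_\gamma\notin\mathcal U$.
\end{lemma}

\begin{proof}
Take $K$ from Lemma~\ref{lem:pliss}(a). Fix $f\in C_c(Y)$ and $\varepsilon>0$. Choose $r$ so small that $f$ differs by less than $\varepsilon/4$ along orbits that follow each other. Cover $\Lambda_K$ by finitely many boxes $\mathcal B(U)$ as above, and in each choose one $v\in\mathcal S(U)$.

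A good passage with $\ell\in[R,R+r]$ gives a cell at $v$. This cell has area at least $ce^{-R}$ and lies in a fixed rectangle $I$. So there are $O(e^R)$ such passages. Each cycle in $\LL_\eps$ with length in $[R,R+r]$ has at least $cR$ of them, which gives the bound $O(e^R/R)$. Finiteness for short cycles follows by using multiples of their periods.

Suppose that, along a sequence $R_j\to\infty$, at least $ce^{R_j}/R_j$ cycles with length in $[R_j,R_j+r]$ satisfy $m_\gamma(f)\ge m(f)+\varepsilon$. After passing to a subsequence, their cells in one of the boxes fill sets $W_j\subset I$ of area bounded below. Let $\nu_j$ be the average of the Dirac masses at $vn_xa_{\tau+t}$, over $(x,\tau)\in W_j$ and $t\in[0,R_j]$. Then $\int D^p\,d\nu_j\le C$, and $\nu_j(f)\ge m(f)+\varepsilon/2$ for large $j$. A limit $\nu_\infty$ is therefore an $a_t$-invariant probability measure different from $m$.

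However, $\nu_j$ is at most a constant times the same average over all of $I$. Since $n_xa_tn_{x'}=n_{x+e^{-t}x'}a_t$, the vague limits of these larger averages are $AN$-invariant. By Lemma~\ref{lem:m} they are multiples of $m$. Thus $\nu_\infty\le Cm$, and ergodicity gives $\nu_\infty=m$, a contradiction. Apply this to finitely many test functions and sum over windows of lengths.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Take $v_0\in\supp m$, and put $\mathcal S=\mathcal S(\{|\sigma|<r\})$ and $\mathcal B=\mathcal B(\{|\sigma|<r\})$. Choose a small $r$ with $\nu(\partial\mathcal S)=0$. Then $m(\mathcal B)=2r^2\nu(\mathcal S)>0$. Below, $C$ is independent of $r$. We make the following choices, in this order.

Choose $\delta<r^3$ so that the $C\delta$-neighbourhood of $\partial\mathcal S$ has $\nu$-measure at most $r\nu(\mathcal S)$. Choose $K$ so that $Y\setminus\Lambda_K$ has measure at most $r\,m(\mathcal B)$, both for $m$ and for all $m_\gamma$ close to $m$, using Lemma~\ref{lem:pliss}(b). Take $\varrho$ from Lemma~\ref{lem:branch}.

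Partition $\{|\sigma|<r\}$ into finitely many sets $U_k$ of diameter less than $\varrho/4$, with boundaries of measure zero. Write $\mathcal S_k=\mathcal S(U_k)$ and $\mathcal B_k=\mathcal B(U_k)$, and discard the indices with $\nu(\mathcal S_k)=0$.

Define $\mathcal B_k^\pm$ by enlarging or shrinking the range of $x$ in $\mathcal B_k$ by $Cr^3$, and that of $\tau$ by $Cr^2$. Define $\mathcal S_k^\pm$ by enlarging or shrinking the range of $q$ in $\mathcal S_k$ by $C\delta$, and $U_k$ by a fixed small amount. We can ensure that
\[
 \sum_k\nu(\mathcal S_k^+\setminus\mathcal S_k^-)\le2r\,\nu(\mathcal S).
\]
Finally, put
\[
 \mathcal C_k^\pm=\{vn_xa_\tau:v\in\mathcal S_k^\pm,\ |x|<\delta,\ 0\le\tau<\delta\},
 \qquad m(\mathcal C_k^\pm)=2\delta^2\nu(\mathcal S_k^\pm).
\]

\emph{Upper bound.} Let $P_k$ be the number of good passages through $\mathcal B_k$ with $\ell\in[R,R+r]$. By \eqref{eq:coord} and \eqref{eq:cell}, their cells at all $v\in\mathcal S_k$ correspond to points of $\mathcal B_k^+\cap\mathcal C_k^+a_{-R}$. Integrating over $v$ and using Theorem~\ref{thm:mix}, we get
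\[
 (1-Cr)\,2\delta^2e^{-R}\nu(\mathcal S_k)\,P_k
 \le m(\mathcal B_k^+)\,m(\mathcal C_k^+)+o(1).
\]
Since $m(\mathcal B_k^+)\le(1+Cr)\,2r^2\nu(\mathcal S_k)$, for large $R$ we have
\begin{equation}\label{eq:upper}
 \sum_kP_k\le(1+Cr)\,m(\mathcal B)\,e^R.
\end{equation}

\emph{Lower bound.} Let $\Lambda'$ be the set of $v\in\Lambda_K$ such that, for all $t\ge t_0$,
\[
 b(v,t)\ge t,\qquad\int_0^tD(va_\tau)^p\,d\tau\le2t\int D^p\,dm.
\]
For large $t_0$ we have $m(Y\setminus\Lambda')\le2r\,m(\mathcal B)$.

A vector in $\mathcal B_k^-\cap\Lambda'\cap\mathcal C_k^-a_{-R}$ defines a branch and lies in one of its cells. The map $h$ sends its disc of definition into a compact subset of $U_k$, so it has a fixed point there. By \eqref{eq:coord}, we obtain a passage through $\mathcal B_k$ with $\ell\in[R,R+r]$.

The resulting closed orbit follows an orbit starting in $\Lambda'$. Its holonomy over the period $\ell$ has derivative $O(e^{-R})$, and the mean of $D^p$ on it is at most $C\int D^p\,dm$. So it is a cycle of $\LL_\eps$, possibly traversed several times, provided $\eps$ is below a constant depending only on $\F$ and $p$.

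Let $P_k'$ be the number of passages through $\mathcal B_k$ of cycles in $\LL_\eps$, with $\ell\in[R,R+r]$. Mixing gives
\[
 (1+Cr)\,2\delta^2e^{-R}\nu(\mathcal S_k)\,P_k'
 \ge m(\mathcal B_k^-\cap\Lambda')\,m(\mathcal C_k^-)-o(1).
\]
Moreover,
\[
 m(\mathcal B_k^-\cap\Lambda')\,\frac{\nu(\mathcal S_k^-)}{\nu(\mathcal S_k)}
 \ge m(\mathcal B_k^-\cap\Lambda')-2r^2\nu(\mathcal S_k\setminus\mathcal S_k^-).
\]
Summing over $k$, we obtain for large $R$
\begin{equation}\label{eq:lower}
 \sum_kP_k'\ge(1-Cr)\,m(\mathcal B)\,e^R.
\end{equation}

\emph{From passages to cycles.} A cycle $\gamma$ has $O(\ell(\gamma))$ passages of a given period. By Lemma~\ref{lem:coarse}, multiply traversed cycles contribute $O(e^{R/2})$ to \eqref{eq:lower}. By the same lemma, the cycles with $m_\gamma$ outside a given neighbourhood of $m$ number $o(e^R/R)$ and contribute $o(e^R)$.

If this neighbourhood is small, each remaining cycle with length in $[R,R+r]$ has $(1+O(r))\,R\,m(\mathcal B)/r$ passages through $\mathcal B$. All but a proportion $O(r)$ of them are good and belong to the boxes $\mathcal B_k$ that were kept. Therefore \eqref{eq:upper} and \eqref{eq:lower} give, for large $R$,
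\[
 \#\{\gamma\in\LL_\eps:R\le\ell(\gamma)\le R+r\}=(1+O(r))\,\frac{re^R}R.
\]
Sum over consecutive windows and let $r\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
By Theorem~\ref{thm:count} and Lemma~\ref{lem:coarse}, the proportion of cycles in $\LL_\eps(R)$ with $m_\gamma$ in a given weak neighbourhood of $m$ tends to $1$. The first inequality follows from $\pi_*m=\mu$, and the second from Lemma~\ref{lem:pliss}(b).
\end{proof}

\section{Open problems}\label{sec:open}

\begin{openproblem}
For almost every foliation of degree $d$, is the number of \emph{all} limit cycles of length at most $R$ asymptotic to $e^R/R$? For every $\F$ considered here, can the moment condition in \eqref{eq:class} be dropped?
\end{openproblem}

Our upper bound needs a stable manifold of definite size along a positive fraction of each cycle. Nearly neutral cycles, and cycles that make a very deep excursion towards $E$, need not have one.

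\begin{openproblem}
Is there a power-saving error term in Theorem~\ref{thm:count}, with $e^R/R$ replaced by $\operatorname{li}(e^R)$?
\end{openproblem}

One would first need a rate in Theorem~\ref{thm:mix}. The argument of Section~\ref{sec:mixing} gives none.

\begin{openproblem}
How many distinct leaves carry a cycle of $\LL_\eps(R)$?
\end{openproblem}

Anosov's conjecture predicts that the leaves of a generic foliation are discs or cylinders. If it holds, Theorem~\ref{thm:count} also counts leaves.

\end{document}
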